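\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\def\Ran{\operatorname{Ran}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\Div{\operatorname{div}}
\def\supp{\operatorname{supp}}
\def\dist{\operatorname{dist}}
\def\Per{\operatorname{Per}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Prop}{Proposition}
\title{Embedded eigenvalues created by a local defect\\ in a periodic medium}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
\noindent We consider whether a compactly supported perturbation of a periodic second order elliptic operator on $\R^d$ can create an eigenvalue inside a band of absolutely continuous spectrum. We show that this happens, with real smooth coefficients, in every dimension $d\ge3$. The periodic operator can be taken arbitrarily close to any given smooth periodic Schr\"odinger operator, and the eigenvalue can be prescribed. We also obtain examples in pure divergence form.
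\end{abstract}

\section{Introduction}\noindent
A localized defect in a crystal can create eigenvalues in the gaps of the spectrum. It is not expected to create one inside a band, because a state of that energy should leak away through the propagating Bloch waves. For constant coefficients this is Rellich's theorem \cite{Re}, and in one dimension it follows from Floquet theory. In higher dimensions it is a long-standing problem; see \cite{KV00} and the surveys \cite{Ku16,Ku23}.

The basic approach is due to Kuchment and Vainberg \cite{KV00}. Irreducibility of the Fermi surface forces an embedded eigenfunction to decay faster than exponentially, and unique continuation at infinity then shows that it vanishes. This applies to separable potentials in dimensions two and three. See \cite{Liu} for discrete Schr\"odinger operators. The known counterexamples lie outside the class of smooth scalar second order operators on $\R^d$. They include periodic graphs \cite{KV06,Sh} and Filonov's operator with H\"older coefficients and a compactly supported eigenfunction \cite{Fi}. The work closest to ours is that of Krymskii, Logunov and Pagano \cite{KLP}. Developing ideas of Pli\'s and Miller, they construct an eigenfunction with double exponential decay in a cylinder. Their coefficients are $C^1$ and are not periodic along the axis, and they ask whether periodicity can be used to exclude fast decay.

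In this article we answer the question for general smooth second order operators in dimension $d\ge3$: embedded defect eigenvalues exist. See Theorem \ref{T:main}. Our leading coefficients are close to constants but are not constant, so we do not decide the problem for $-\Delta+V$ itself.

We use an idea of Agmon, Herbst and Maad Sasane \cite{AHM}. They treat the persistence of an embedded eigenvalue as an equation for the perturbation $W$, whose linearization is $W\mapsto W\varphi_0$, where $\varphi_0$ is the eigenfunction. In \cite[Theorem 4]{AHM} infinitely many conditions are satisfied at once by dividing by $\varphi_0$ where it does not vanish. We apply this to an approximate solution in the exterior of a ball. Our $W$ has to be periodic, so a correction made in one period cell acts in all the others. We therefore take a sum of Gaussian beams with random frequencies and divide by one beam at a time, chosen so that the correction is nonresonant in the other cells.

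In Section \ref{S:prel} we construct the leading coefficients and the weight which governs the decay. In Section \ref{S:beams} we construct the beams, which are the approximate solutions introduced by H\"ormander \cite{Ho}.

In Section \ref{S:linear} we solve the linearized equation. Self-adjointness causes an obstruction, since the Wronskian current of a solution and one of its translates is conserved. We deal with it by Lagrange multipliers lying in a spectral subspace of a Witten Laplacian \cite{Wi,HS}.

In Section \ref{S:proof} we solve the nonlinear equation, show that the multipliers vanish, and fill in the defect. Section \ref{S:div} gives an application to operators without a potential.

\section{Assumptions and result}\label{S:main}\noindent
We assume that:
\begin{enumerate}
\item[(H1)] $d\ge3$, and $V_0$ is a real, smooth, $\Z^d$-periodic function on $\R^d$.
\item[(H2)] $E$ belongs to the spectrum of $-\Delta+V_0$.
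\end{enumerate}
We recall some facts about an elliptic operator $-\Div A\nabla+V$ with real smooth periodic coefficients \cite{Ku16}. Its spectrum is the union of the bands, which are the ranges of the ordered eigenvalues of its Floquet fibres. It has no singular continuous spectrum. A number is an eigenvalue if and only if it is an eigenvalue of every fibre. If $A=I$, there are no eigenvalues \cite{Th}.

\begin{Thm}\label{T:main}
Suppose that (H1) and (H2) hold, and let $k_0\in\mathbb N$, $\epsilon_0>0$ and $E_*>E$. Then there exist an integer $\rho$, a positive definite matrix function $A$ and a function $V$, both real, smooth and $\rho\Z^d$-periodic, and a real $Q\in C_0^\infty(\R^d)$ such that:
\begin{enumerate}
\item[(i)] $\|A-I\|_{C^{k_0}}+\|V-V_0\|_{C^{k_0}}<\epsilon_0$.
\item[(ii)] The spectrum of $H=-\Div A\nabla+V$ is purely absolutely continuous in $(-\infty,E_*]$, and $E$ is an interior point of a band of $H$.
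\item[(iii)] $E$ is an eigenvalue of $H+Q$, with an eigenfunction satisfying $|u(x)|\le C\exp(-e^{c|x|})$ for some $c,C>0$.
\end{enumerate}
\end{Thm}

The proof uses a small number $\delta>0$ depending only on $d$. We put $\delta_1=(2d+6)\delta$. In an exponent $C\delta$, the constant $C$ depends only on $d$. We then choose, in this order, small numbers $\epsilon,\kappa$ and large numbers $R,\rho,\lambda$. Among these, only $\lambda$ depends on $V_0$ and $E$, apart from an upper bound on $\epsilon$ imposed in Section \ref{S:proof}. We write $B_r$ for the closed ball $\{|x|\le r\}$, and
\[
\Gamma=\rho\Z^d,\qquad f^m(x)=f(x+m),\qquad \Per f=\sum_{m\in\Gamma}f^m,\qquad \tau(x)=\lambda e^{\kappa\langle x\rangle}.
\]
Constants implied by $\lesssim$ and $\asymp$ are independent of $\lambda$ and of the location in $\R^d$. A quantity is \emph{negligible} if it is $O(\tau^{-n})$ for every $n$, with $\tau$ evaluated at the location in question. The set $\Gamma_+$ contains one vector from each pair $\pm m\in\Gamma\setminus\{0\}$.

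\section{Preliminary lemmas on the weight}\label{S:prel}\noindent
Let $\mathsf M_n$, $1\le n\le d(d+1)/2$, be a basis of the real symmetric matrices, and set
\[
\gamma(x)=\sum_{a=1}^d\sum_n\sin(2\pi nx_a)\mathsf M_n,\qquad A=I+\epsilon\gamma .
\]
For orthogonal unit vectors $\nu,e$, with $\partial_\nu,\partial_e$ denoting derivatives in $x$, let
\[
B(x,\nu,e)=-\partial_\nu\gamma(\nu,\nu)+\partial_\nu\gamma(e,e)-2\partial_e\gamma(\nu,e).
\]
\begin{Lem}\label{L:corrector}
There is a smooth function $g(x,\nu)$ on $\mathbb T^d\times S^{d-1}$ such that $B_g:=B-2(\partial_\nu^2+\partial_e^2)g$ satisfies $\max_{e\perp\nu}B_g>0$ for all $(x,\nu)$.
\end{Lem}
\begin{proof}
The average over $e$ of $2(\partial_\nu^2+\partial_e^2)$ is an elliptic operator $\mathcal D_\nu$ with constant coefficients. Since $B$ has mean zero in $x$, there is a smooth $g_1$ such that $B_{g_1}$ has average zero in $e$. Let $\vartheta(x,\nu)$ be the average of $B_{g_1}^2$ in $e$, and let $\bar\vartheta(\nu)$ be the mean of $\vartheta$ in $x$.

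Suppose that $\bar\vartheta(\nu)=0$, and choose $a$ with $\nu_a\neq0$. Taking Fourier coefficients in $x$, we find that the function $\nu_a\mathsf M(e,e)-2e_a\mathsf M(\nu,e)$ of $e$ is a combination of $1$ and $e_a^2$. This holds for each $\mathsf M=\mathsf M_n$, and hence for every symmetric $\mathsf M$. Taking $\mathsf M\nu=0$ gives a contradiction, as the quadratic forms on $\nu^\perp$ form a space of dimension at least three. Thus $\bar\vartheta\ge c>0$.

Solve $\mathcal D_\nu g_2=\vartheta-\bar\vartheta$ and put $g=g_1+tg_2$ with $t>0$. Where $\vartheta<\bar\vartheta$, the average of $B_g$ in $e$ is positive. Elsewhere $\max_eB_{g_1}$ has a positive lower bound, so it suffices to take $t$ small.
\end{proof}

Let $\chi_0$ be smooth, zero near $0$ and equal to $1$ for $|x|\ge1$. Let $\psi_0\in C_0^\infty$ equal $1$ near $[-\frac12,\frac12]^d$. With $\nu=x/|x|$, and vectors $t_n\in B_1$ to be chosen below, we define
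\[
F=-\kappa^{-1}\tau e^{\kappa\epsilon\chi_0g(x,\nu)}+\sum_{n\in\Z^d}\tau(n)^{1-\delta}\psi_0(x-n)\,t_n\cdot(x-n),\qquad \ell=\nabla F.
\]
Then $|\partial^\alpha F|\lesssim\tau$ and $|\ell|\le2\tau$. For $|x|\ge1$, with constants independent of $\kappa,R,\rho$,
\begin{equation}\label{E:ell}
\begin{aligned}
\ell&=-\tau e^{\kappa\epsilon g}(\nu+\epsilon\nabla_xg)+O(\tau/|x|),\\
\nabla^2F&=-\tau\bigl(\epsilon\nabla_x^2g+O(\kappa+1/|x|)\bigr).
\end{aligned}
\end{equation}
We look for a solution of the form $u=e^Fa$, and so we introduce
\[
P=e^{-F}(\Div A\nabla+E-V_0)e^F,\qquad p(x,\xi)=A\zeta\cdot\zeta,\qquad \zeta=\ell+i\xi .
\]
The set $\Sigma_x=\{\xi\in\R^d;\;p(x,\xi)=0\}$ is a $(d-2)$-sphere for the inner product given by $A(x)$. We put $\mathcal B(x,\xi)=\Re(A\bar\zeta\cdot\nabla_xp)$, which is even in $\xi$.

\begin{Lem}\label{L:caps}
There are $c_0>0$ and, for $|x|\ge R$, caps $\mathcal C_x\subset\Sigma_x$ of radius $c_0\tau$ such that:
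\begin{enumerate}
\item[(i)] $\mathcal B(x',\xi)\gtrsim\tau^3$ if $|x'-x|\le c_0$ and $\dist(\xi,\pm\mathcal C_x)\le c_0\tau$.
\item[(ii)] $\dist(\mathcal C_x,\pm\mathcal C_{x'})\ge c_0\tau$ if $\dist(x'-x,\Z^d)\le c_0$ and $|\ell(x)+\ell(x')|\le c_0\tau$.
\end{enumerate}
\end{Lem}
\begin{proof}
By compactness there is $r_0>0$ such that for each $(x,\nu)$ we have $B_g>r_0$ on the $r_0$-neighborhood of some triple $(x,\nu,e)$. Partition $\mathbb T^d\times S^{d-1}$ into pieces of diameter at most $r\ll r_0$. Call two pieces opposite if one is within distance $r$ of the image of the other under $\nu\mapsto-\nu$. We can arrange that each piece has at most $C(d)$ opposite pieces.

Fix a point $(x_i,\nu_i)$ in each piece. Choose successively unit vectors $e_i\perp\nu_i$, within $r_0/2$ of the corresponding $e$, so that $|e_i\pm e_{i'}|\ge c(d)r_0$ for opposite pieces. This is possible because $d-2\ge1$. If $(x,x/|x|)$ lies in the $i$th piece, center $\mathcal C_x$ at the point of $\Sigma_x$ nearest to $\tau e_i$. Then (ii) follows from \eqref{E:ell}. For $\xi=\tau(e+O(\epsilon))$, \eqref{E:ell} also gives
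\[
\mathcal B=2\nabla^2F(A\zeta,A\bar\zeta)+\Re\,(A\bar\zeta\cdot\nabla A)(\zeta,\zeta)=\tau^3\bigl(\epsilon B_g+O(\epsilon^2+\kappa+1/R)\bigr).
\]
This proves (i) for small $c_0$.
\end{proof}

For $m\in\Gamma\setminus\{0\}$ let
\begin{gather*}
S_m=F+F^m,\qquad \sigma_m=\nabla S_m,\qquad \tau_m=\lambda e^{\kappa|m|/2},\\
h_m=\tau_m^{1/2+2\delta_1},\qquad Z_m=\{|\sigma_m|\le5h_m\}.
\end{gather*}
Note that $Z_{-m}=Z_m+m$.

\begin{Lem}\label{L:zones}
The vectors $t_n$ can be chosen so that for all $m\in\Gamma\setminus\{0\}$:
\begin{enumerate}
\item[(i)] $|\ell-\ell^m|\ge\tau^{3/4}$ on $\R^d$.
\item[(ii)] $\tau+\tau^m\lesssim\tau_m^{1+\delta}+|\sigma_m|$ on $\R^d$. On $Z_m$ we have $\tau_m\lesssim\tau\asymp\tau^m\lesssim\tau_m^{1+\delta}$ and $|x|,|x+m|\ge100R$. The sets $Z_m$ are pairwise disjoint.
\item[(iii)] $Z_m$ is covered by $\tau_m^{C\delta}$ balls of radius $\tau_m^{-1/2}$.
\end{enumerate}
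\end{Lem}
\begin{proof}
If $\tau/\tau^m\notin[1/10,10]$, then $|\ell\pm\ell^m|\ge(\tau+\tau^m)/4$. Otherwise $\bigl||x|-|x+m|\bigr|\le C/\kappa$, so both $|x|$ and $|x+m|$ are at least $|m|/2-C/\kappa\ge100R$. We consider this case.

By \eqref{E:ell}, $\ell=-\Psi_x(\tau\nu)+O(\tau/|x|)$. Here $\Psi_x$ is homogeneous of degree one, is $\Z^d$-periodic in $x$, and differs from the identity by a map with Lipschitz constant $O(\epsilon)$. Comparing
\begin{align*}
|\tau\nu-\tau^m\nu^m|^2&=(\tau-\tau^m)^2+\tau\tau^m|\nu-\nu^m|^2,\\
|m|^2&=(|x|-|x+m|)^2+|x||x+m||\nu-\nu^m|^2,
\end{align*}
we get $|\ell-\ell^m|\ge(c_\kappa|m|-C)\tau/|x|$. This proves (i) when $\rho$ is large.

Suppose that $|\sigma_m|\le\epsilon(\tau+\tau^m)$, as is the case on $Z_m$. Then $|\nu+\nu^m|\le C\epsilon$, and hence $|x|\le(1+C\epsilon)|m|/2+C/\kappa$. This gives the bounds in (ii). Disjointness follows from (i), since $\sigma_m-\sigma_{m'}=\ell^m-\ell^{m'}$.

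For (iii), choose the $t_n$ independently and uniformly. Consider a grid of mesh $\tau_m^{-1/2}/d$. The $O(|m|^d\tau_m^{d/2})$ grid points which can lie near $Z_m$ each satisfy $|\sigma_m|\le6h_m$ with probability $\lesssim(h_m\tau_m^{\delta-1})^d$. This is seen by varying $t_n$ for the nearest $n$. By Markov's inequality, (iii) fails for a given $m$ with probability at most $\tau_m^{-\delta}$. These probabilities have sum less than one.
\end{proof}

Let $\theta_m$ be a fixed smooth function of $|\sigma_m|/h_m$, equal to $1$ where $|\sigma_m|\le4h_m$ and supported in $Z_m$. By (iii), there is a function $\hat\tau\asymp\tau$ which is locally constant near $Z_m$. We put
\[
D_m=\nabla-\sigma_m,\qquad H_m^0=D_m^*D_m,\qquad H_m^1=H_m^0-2\nabla^2S_m .
\]
These are the Witten Laplacians on functions and on vector fields. They satisfy $D_mH^0_m=H_m^1D_m$. Green's identity takes the form
\begin{equation}\label{E:Green}
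\begin{aligned}
J_m(f_1,f_2)&:=f_2^mA(\nabla+\ell)f_1-f_1\bigl(A(\nabla+\ell)f_2\bigr)^m,\\
-D_m^*J_m(f_1,f_2)&=f_2^mPf_1-f_1(Pf_2)^m .
\end{aligned}
\end{equation}
It remains true when a $\Gamma$-periodic function is added to $P$.

\begin{Lem}\label{L:Witten}
There is a threshold in $[h_m^2,2h_m^2]$ such that the spectral projections $\Pi_m^i$ of $H^i_m$ below it, $i=0,1$, have the following properties.
\begin{enumerate}
\item[(i)] Their rank is $\lesssim\tau_m^{C\delta}$. The operator $D_m$ maps $\Ran\Pi_m^0$ into $\Ran\Pi_m^1$, and $D_m^*$ maps $\Ran\Pi_m^1$ into $\Ran\Pi_m^0$.
\item[(ii)] Let $\varphi\in\Ran\Pi^i_m$ and $\|\varphi\|_2=1$. Then $|\partial^\alpha\varphi|\lesssim h_m^{d/2+|\alpha|}$ on $Z_m$. Where $|\sigma_m|\ge3h_m$, we have $|\partial^\alpha\varphi|\lesssim(\tau+\tau^m)^{-n}$ for every $n$.
\item[(iii)] For every real $t$, the commutator $[\Pi_m^i,\hat\tau^t\theta_m]$ has negligible norm on $L^2$.
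\end{enumerate}
\end{Lem}
\begin{proof}
We omit $m$ and $i$. By Lemma \ref{L:zones}(ii), $H$ differs from $-\Delta+|\sigma|^2$ by a potential of norm at most $(h^2+|\sigma|^2)/100$. Thus $H\ge-h^2$, and its spectrum is discrete. Let $\mathcal V$ be its spectral subspace for $(-\infty,3h^2]$.

Let $\Phi=n\chi(|\sigma|/h)\log(\tau+\tau^m)$, where $\chi=0$ below $2$ and $\chi=1$ above $5/2$. Then $|\nabla\Phi|=o(h)$. For an eigenfunction $\varphi\in\mathcal V$ with eigenvalue $z$, Agmon's identity \cite{Ag}
\[
\langle(H-z-|\nabla\Phi|^2)e^\Phi\varphi,e^\Phi\varphi\rangle=0
\]
gives $\|e^\Phi\varphi\|_2\lesssim\|\varphi\|_2$. Local elliptic estimates now give the second bound in (ii) for eigenfunctions.

For any $\varphi\in\mathcal V$ we have $\|H^n\varphi\|_2\le(3h^2)^n\|\varphi\|_2$. Elliptic estimates on balls of radius $1/h$ give the first bound in (ii). Hence an orthonormal eigenbasis of $\mathcal V$ satisfies $\sum|\varphi_j|^2\lesssim h^d$ on $Z$. Each $\varphi_j$ has most of its mass in $Z$, so $\dim\mathcal V\lesssim h^d|Z|\lesssim\tau_m^{C\delta}$. This proves (i) and (ii).

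The dimension bound lets us choose the threshold at distance at least $1$ from both spectra. If $H\varphi=z\varphi$ with $z$ below it, then $(H-z)\hat\tau^t\theta\varphi$ is negligible by (ii). Hence so is $(1-\Pi)\hat\tau^t\theta\varphi$, and (iii) follows.
\end{proof}

\section{Wave packets and beams}\label{S:beams}\noindent
Choose a set of \emph{sites} $y$, separated by distances $\gtrsim\tau_y^{-1/2}$, where $\tau_y=\tau(y)$, so that the balls $|Y|\le1$ cover $\R^d$. Here $Y=\tau_y^{1/2}(x-y)$. A site is \emph{outer} if $|y|\ge R$ and \emph{inner} otherwise. A \emph{packet at $(y,\xi)$} is a function $e^{i\xi\cdot x}\varphi(Y)$, where $\varphi$ is supported in $|Y|\le\tau_y^\delta$ and each Schwartz seminorm of $\varphi$ is $\lesssim1$.

Let $\chi_y$ be a partition of unity supported in $|Y|\le2$ and uniformly smooth in $Y$. Let $\tilde\chi\in C_0^\infty(B_3)$ equal $1$ on $B_2$. Expanding $\chi_yf$ in a Fourier series in $Y$, we write
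\[
f=\sum_y\sum_{\xi\in\tau_y^{1/2}\Z^d}f_{y\xi}\,e_{y\xi},\qquad e_{y\xi}=\tilde\chi(Y)e^{i\xi\cdot x}.
\]
\begin{Lem}\label{L:packets}
Let $\tau=\tau_y$. In the following, $v$, $b$ and $f'$ denote packets at $(y,\xi)$.
\begin{enumerate}
\item[(i)] If $p=p(y,\xi)$ satisfies $|p|\ge\tau^{3/2}$, then $P(e_{y\xi}/p)=e_{y\xi}+(\tau^{3/2}/|p|+\tau^{-1/2})f'$.
\item[(ii)] If $|\xi|\lesssim\tau$ and $\mathcal B(y,\xi)\gtrsim\tau^3$, then for each packet $f$ at $(y,\xi)$ there is $v$ with $P(\tau^{-3/2}v)=f+\tau^{-1/2}f'$.
\item[(iii)] If in (ii) also $\xi\in\Sigma_y$, then for each $K$ there is $b$ with $Pb=\tau^{-K}f'$ and $|b|\gtrsim1$ on $|Y|\le3$.
\end{enumerate}
\end{Lem}
\begin{proof}
Part (i) follows by freezing the coefficients at $y$, since $|p|\gtrsim|\xi|^2$ for $|\xi|\ge3\tau$. For $|\xi|\lesssim\tau$, Taylor's formula gives
\[
e^{-i\xi\cdot x}Pe^{i\xi\cdot x}=\tau^{3/2}(T+\tau^{-1/2}T_1),\qquad T=\tau^{-3/2}p+\beta\cdot\partial_Y+\beta'\cdot Y.
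\]
Here $\beta=2A\zeta/\tau$ and $\beta'=\nabla_xp/\tau^2$ are bounded, and $T_1$ maps envelopes of packets to envelopes of packets. We have $[T,T^*]=2\Re\bar\beta\cdot\beta'=4\mathcal B/\tau^3\asymp1$.

Thus an affine symplectic map with bounded linear part reduces $T$ to $c(\partial_1+Y_1)$ with $c\asymp1$. The operator $\partial_1+Y_1$ has the right inverse $(Y_1-\partial_1)(Y_1^2-\partial_1^2+1)^{-1}$, whose Weyl symbol is bounded with all its derivatives. By symplectic covariance \cite{Fo}, $T$ has a right inverse with the same property, uniformly in its constant term. It is therefore uniformly continuous on the Schwartz space. Cutting off at $|Y|\asymp\tau^\delta$ proves (ii).

If $p=0$, the same reduction shows that $\ker T$ contains a Gaussian centered at $Y=0$, with uniformly nondegenerate parameters. Cut it off and correct it finitely many times by (ii). This proves (iii).
\end{proof}

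At each outer site we place a large fixed number $n_0$ of frequencies in $\mathcal C_y$, together with their negatives. They are labelled by an index $j$, with site $y_j$ and frequency $\eta_j$. The index $\bar\jmath$ corresponds to $(y_j,-\eta_j)$. We fix constants $c_1\ll c_0^2$ and $C_0\gg1/c_1$. An index $l$ is a \emph{neighbor of $y$ in the cell $m\in\Gamma$} if
\[
C_0^{-1}\le\tau(y_l)/\tau_y\le C_0,\qquad |y_l-y-m|\le C_0\tau_y^{-1/2+\delta}.
\]
Only $O((\log\tau_y)^d)$ cells occur, so $y$ has $\lesssim\tau_y^{(d+1)\delta}$ neighbors.

\begin{Lem}\label{L:random}
The frequencies can be chosen so that the following holds at every outer site $y$, with $\tau=\tau_y$.
\begin{enumerate}
\item[(i)] The vectors $(\ell(y)+i\eta_j)/\tau$ with $y_j=y$ span $\mathbb C^d$ uniformly.
\item[(ii)] If $\xi\in\tau^{1/2}\Z^d$ and $|\xi|\le3\tau$, then at least one of the following holds.
\begin{enumerate}
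\item[(a)] There is $j$ with $y_j=y$ such that $|p(y_l,\xi-\eta_j+\eta_l)|\ge\tau^{3/2+2\delta}$ for all neighbors $l\ne j$.
\item[(b)] There is a neighbor $k$ with $|\xi-\eta_k|+\min_\pm|\ell(y_k)\pm\ell(y)|\le\tau^{1/2+\delta_1}$.
\end{enumerate}
\item[(iii)] Let $\dist(y,Z_m)\le2\tau^{-1/2+\delta}$, and let $j,k,l$ be neighbors of $y$. Then $|\eta_j+\eta_k|\ge\tau^{3/4}$ unless $k=\bar\jmath$. If $j$ is in the cell $0$, $k$ is in the cell $m$, and $l\notin\{\bar\jmath,\bar k\}$, then $|p(y_l,\eta_j+\eta_k+\eta_l)|\ge\tau^{7/4}$.
\end{enumerate}
\end{Lem}
\begin{proof}
Choose $d-1$ subcaps of $\mathcal C_y$, of radius $\asymp\tau$, such that vectors taken one from each are uniformly independent. Draw the frequencies independently and uniformly from these subcaps in turn. Then (i) holds. We shall use the elementary fact that an affine function $f$ on $\Sigma_y$ satisfies $|f(\eta_j)|\le t\sup_{\Sigma_y}|f|$ with probability $\lesssim t^{1/2}$.

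Fix $y,\xi$, an index $j$ at $y$ and a neighbor $l\notin\{j,\bar\jmath\}$. Condition on $\eta_l$, and put $z=\xi+\eta_l$, $\ell=\ell(y)$, $\ell'=\ell(y_l)$. In the inner product $A(y)$, and up to an error $O(\tau^{3/2+\delta})$,
\[
p(y_l,z-\eta)=|\ell'|^2-|\ell|^2-|z|^2+2z\cdot\eta+2i\ell'\cdot(z-\eta),\qquad\eta\in\Sigma_y.
\]
We claim that the supremum $\tau L$ of the modulus of the right side satisfies $L\gtrsim|z|+\min_\pm|\ell'\pm\ell|$. We may assume $L\ll\tau$. The terms linear in $\eta$ show that the components of $z$ and $\ell'$ orthogonal to $\ell$ are $O(L)$. The imaginary constant term then gives $z=O(L)$, and the real one gives $|\ell'|-|\ell|=O(L)$. This proves the claim.

Let $\Omega_{jl}$ be the event that the inequality in (a) fails for $j,l$ and that in (b) fails for $k=\bar l$. By the claim, its probability conditioned on all other frequencies is $\lesssim\tau^{(2\delta-\delta_1)/2}=\tau^{-(d+2)\delta}$. The same bound holds for $l=\bar\jmath$, since $\Re p(y,\xi-2\eta)$ is affine on $\Sigma_y$ with mean at most $-3|\ell|^2$.

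If (a) and (b) both fail, then for each of the $n_0$ independent frequencies $j$ at $y$ some event $\Omega_{j,l(j)}$ occurs. Identify conjugate indices and discard loops. The graph $j\mapsto l(j)$ is then $3$-colorable. So there are $n_0/3$ of these $j$, none of which is $l(j')$ for another one. Their events are independent when the remaining frequencies are fixed. Summing over the choices, failure has probability $\lesssim\tau^{-\delta n_0/3}$. For large $n_0$ the sum over all $(y,\xi)$ is $O(1/\lambda)$.

Each inequality in (iii) fails with probability $\lesssim\tau^{-1/8}$. This is clear for the first. For the second, $z=\eta_j+\eta_k$ satisfies $|z|\gtrsim\tau$ by Lemma \ref{L:caps}(ii). If $l\notin\{j,k\}$, then $\Re p(y_l,z+\eta_l)$ is affine in $\eta_l$ with mean $-|z|^2$ over the sphere. If $l\in\{j,k\}$, it is affine in $\eta_l$ with mean at most $-3|\ell(y_l)|^2$. By Lemma \ref{L:zones}(iii) there are $\lesssim\tau_m^{C\delta}$ such inequalities for each $m$. The total probability of failure therefore tends to zero as $\lambda\to\infty$.
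\end{proof}

Fix $K=d+k_0+4$. Let the \emph{beam} $b_j$ be the packet of Lemma \ref{L:packets}(iii) at $(y_j,\eta_j)$, multiplied by a complex amplitude of modulus between $1$ and $2$. We take $b_{\bar\jmath}=\overline{b_j}$ and put
\[
a_0=\sum_jb_j,\qquad N=\sum_jb_jb_{\bar\jmath}.
\]
Then $a_0$ is real, and $N\asymp1$ for $|x|\ge R+1$.

We also need an auxiliary source with corners. It will let us control the flux leaving the defect. Let $e$ run through a finite $1/100$-dense subset of $S^{d-1}$. For each $e$ choose independent unit vectors $w_1,\dots,w_d$ within $1/10$ of $-e$. Let $\Theta_e$ equal $\prod t_a(1-t_a)$ at the point $10Re+\sum t_aw_a$, $t\in[0,1]^d$, and zero elsewhere. Then $\Theta=\sum_e\Theta_e$ is supported in $B_{11R}$ and has an integrable Fourier transform. For $m\in\Gamma\setminus\{0\}$ put
\[
n_m=-m/|m|,\qquad \Lambda_m(f)=\int e^{S_m}\Theta f^m\,dx\Big/\int e^{S_m}\Theta\,dx .
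\]
\begin{Lem}\label{L:source}
\begin{enumerate}
\item[(i)] $S_m$ increases along every segment from $B_{11R}$ to $30Rn_m$. Moreover, $\sup_{B_{R+1}}e^{S_m}\lesssim e^{-c\tau(m)}\int e^{S_m}\Theta$.
\item[(ii)] For each $m$ there is a beam $j(m)$ with $|\Lambda_m(b_{j(m)})|\gtrsim1$.
\item[(iii)] The amplitudes can be chosen so that $\Lambda_m(a_0)=0$ for all $m$, and $|a_0|+|\nabla a_0|/\tau\ge\lambda^{-d}$ on $|x|=20R$.
\end{enumerate}
\end{Lem}
\begin{proof}
On $B_{30R}$ we have $|\sigma_m|\asymp\tau(m)$, and the direction of $\sigma_m$ is within $1/100$ of $n_m$. So $S_m$ increases at a rate $\asymp\tau(m)$ in each unit direction $w$ with $w\cdot n_m\ge1/10$. This gives the first assertion.

If $e\cdot n_m\ge1/2$, the measure $e^{S_m}\Theta_e\,dx$ concentrates at the vertex $10Re$ on the scale $1/\tau(m)$. Its mass is $\asymp\tau(m)^{-2d}e^{S_m(10Re)}$. At points of $B_{11R}$ with $x\cdot n_m\le6R$, the value of $S_m$ is smaller by $c\tau(m)$ than at the vertex nearest to $10Rn_m$. These points include $B_{R+1}$ and the supports of the other $\Theta_e$. This proves (i).

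Take the $\Theta_e$ of largest mass, and a beam $b_j$ whose ball $|Y|\le1$ contains $10Re+m$. Let $\alpha_a=-\sigma_m(10Re)\cdot w_a\asymp\tau(m)$. Rescaling $t$ by $\tau(m)$ gives
\[
\Lambda_m(b_j)=c\,b_j(10Re+m)\prod_a(1-i\eta_j\cdot w_a/\alpha_a)^{-2}+o(1),\qquad c\asymp1.
\]
This proves (ii).

A beam meets at most one of the balls $B_{11R}+m$, $m\ne0$. If it meets one, choose its phase so that $\Re\Lambda_m(b_j)=0$. Then $\Lambda_m(a_0)=0$. The beams meeting the sphere $|x|=20R$ are different ones, and we choose their amplitudes uniformly at random, independently for distinct conjugate pairs.

We have $\nabla b_j=i\eta_jb_j+O(\tau^{1/2})$. By Lemma \ref{L:random}(i), the real linear map from the amplitudes at the nearest site to $(a_0,\nabla a_0/\tau)(x)$ has $d$ singular values $\gtrsim1$. This vector therefore has length at most $2t$ with probability $\lesssim t^d$. Its Lipschitz constant in $x$ is $\lesssim\lambda$, so it suffices to test $O((\lambda/t)^{d-1})$ points of the sphere. Taking $t=\lambda^{-d}$ proves (iii).
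\end{proof}

\section{The equation $Pv+Wa_0=r$}\label{S:linear}\noindent
We measure errors by their distance in phase space from the beams. Let
\begin{gather*}
\omega_{y\xi}=\min\Bigl(\tau_y,\ \min_j\bigl(1+\tau_y|y-y_j|^2+|\xi-\eta_j|^2/\tau_y\bigr)\Bigr),\\
\|f\|_{s,t}=\sup_y\tau_y^{-t}\sum_\xi|f_{y\xi}|\,\omega_{y\xi}^s .
\end{gather*}
For potentials we use the norm $|W|_{s,t}$, defined in the same way with the weight $\tilde\omega_{y\xi}=\min(\tau_y,1+|\xi|^2/\tau_y)$. We always assume $s\ge K$. Note that $|f|\lesssim\tau^t\|f\|_{s,t}$.

Let $y$ be outer. The index $(y,\xi)$ is \emph{favorable} if $\omega_{y\xi}\le c_1\tau_y$. Otherwise it is \emph{elliptic} if $|p(y,\xi)|\ge\tau_y^{3/2+\delta}$, and \emph{resonant} if not. By Lemma \ref{L:caps}(i), Lemma \ref{L:packets}(ii) applies at favorable indices.

\begin{Lem}\label{L:norms}
Let $f_i$ be packets at $(y_i,\xi_i)$, and let $f=\sum c_if_i$.
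\begin{enumerate}
\item[(i)] If $\sum_{y_i=y}|c_i|\omega_{y\xi_i}^s\le\tau_y^t$ for all $y$, then $\|f\|_{s,t}\lesssim1$.
\item[(ii)] Let $0\le t\le1$. If $|\xi_i|\lesssim\tau(y_i)$ and $\sum_{y_i=y}|c_i|\le\tau_y^{t-s}$ for all $y$, then $|\Per f|_{s,t+\delta/4}+\|\Per f\|_{C^{\lfloor s\rfloor-2}}\lesssim1$.
\end{enumerate}
Moreover, for all $W,v,v'$:
\begin{enumerate}
\item[(iii)] $\|Wv\|_{s,t+t'}\lesssim|W|_{s,t}\|v\|_{s,t'}$.
\item[(iv)] If one of $v,v'$ is vector valued, then
\[
\tau_m^{d/4}\bigl\|\hat\tau^{s-t-t'}\theta_m\Pi^1_m(v\,v'^m)\bigr\|_2\lesssim\tau_m^{C\delta}\|v\|_{s,t}\|v'\|_{s,t'}.
\]
Pairs of packets at favorable indices contribute negligibly to the left side.
\end{enumerate}
\end{Lem}
\begin{proof}
The coefficient at $(y',\xi')$ of a packet at $(y,\xi)$ decays faster than any power of $1+\tau^{1/2}|y-y'|+\tau^{-1/2}|\xi-\xi'|$. The ratio of the weights is bounded by a multiple of the square of this quantity. This proves (i), for either weight. Part (iii) follows from $\omega_{y,\xi+\xi'}\le2\omega_{y\xi}\tilde\omega_{y\xi'}$.

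For (ii), fix a site $y'$ and $m\in\Gamma$, and put $\tau'=\tau(y')$, $\tau=\tau(y'+m)$. Suppose first that $\tau\le\tau'$. Near $y'$ the translated packets are packets on the finer scale, with amplitudes decaying rapidly away from their centers. Their weight $\tilde\omega$ is $\lesssim1+\tau^2/\tau'\lesssim\tau$. So $f^m$ contributes $\lesssim\tau^t\le\tau'^t$.

If $\tau>\tau'$, then effectively $O((\tau/\tau')^{d/2})$ sites contribute, with weight at most $\tau'$. The contribution is $\lesssim(\tau/\tau')^{d/2}\tau'^s\tau^{t-s}\le\tau'^t(\tau'/\tau)$. Since $\sum_m\min(1,\tau'/\tau)\lesssim(\log\tau')^d$, the first bound follows. The second follows from $|\partial^\alpha f|\lesssim\tau^{|\alpha|+t-s}$.

For (iv), by Lemma \ref{L:Witten} it suffices to pair $v\,v'^m$ with $\hat\tau^{s-t-t'}\theta_m^2\varphi$, where $\varphi$ is a normalized eigenfunction in $\Ran\Pi_m^1$. Expand $v$ and $v'$. If two indices are both favorable, then $|\xi+\xi'|\ge c_0\tau/2$ by Lemma \ref{L:caps}(ii). Their contribution is negligible, by integration by parts. The other terms have a sum which is pointwise $\lesssim\tau^{t+t'-s}\|v\|_{s,t}\|v'\|_{s,t'}$. Finally, $\|\varphi\|_{L^1(Z_m)}\lesssim\tau_m^{-d/4+C\delta}$.
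\end{proof}

In particular, $\|a_0\|_{s,0}+\|\nabla a_0\|_{s,1}+\|Pa_0\|_{s,-K}\lesssim1$ for every $s$.

Let $r^{\rm in}$ and $r^{\rm res}$ be the parts of the expansion of $r$ at inner sites and at resonant indices. Applying Lemma \ref{L:packets} to the remaining terms defines a linear operator $\mathsf E$, independent of $s$, such that
\begin{equation}\label{E:E}
\begin{gathered}
P\mathsf Er=r-r^{\rm in}-r^{\rm res}+r',\\
\|r'\|_{s,t-\delta}+\|\mathsf Er\|_{s,t-3/2}+\|\nabla\mathsf Er\|_{s,t-1/2}\lesssim\|r\|_{s,t}.
\end{gathered}
\end{equation}
We shall remove $r^{\rm res}$ by a periodic potential. The next lemma controls the other effects of that potential.

\begin{Lem}\label{L:harmless}
Let $w$ be a packet at $(y,z)$, where $y$ is outer and $c_1\tau_y\le|z|\le10\tau_y$. Let $3/2+2\delta\le n\le7/4$. Suppose that $l$ is not a neighbor of $y$, or that $|p(y_l,z+\eta_l)|\gtrsim\tau_y^n$. Then for $m\in\Gamma$ the coefficients of $w^{-m}b_l$ are $O((\tau_y+\tau_{y'})^{-\infty})$ at all outer indices $(y',\xi')$ which are not favorable and satisfy $|p(y',\xi')|\le c\tau_{y'}^n$.
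\end{Lem}
\begin{proof}
Let $\tau'=\tau(y_l)$. We need only consider a nonzero product, and indices with $|y'-y_l|\lesssim\tau'^{-1/2+\delta}$ and $|\xi'-z-\eta_l|\le\max(\tau_y,\tau')^{1/2+\delta}$. If $\tau'>C_0\tau_y$, such an index is favorable. If $\tau'<\tau_y/C_0$, then $|\xi'|\ge10\tau'$ and $|p(y',\xi')|\gtrsim\tau'^2$. In the remaining case $l$ is a neighbor, and $p(y',\xi')=p(y_l,z+\eta_l)+O(\tau_y^{3/2+\delta})$.
\end{proof}

We call these products \emph{harmless of order $n$}. We use the same name for their sums, when the coefficients at each site have bounded $\ell^1$ norm. The resonant part of a harmless function is negligible.

We now introduce the multipliers. For $\mu=(\mu_m)_{m\in\Gamma_+}$ put
\[
M\mu=\sum_{m\in\Gamma_+}M_m\mu_m,\qquad M_m\mu_m=\theta_m\mu_m\,a_0^m/N^m .
\]
Let $\mathcal X_s$ be the Banach space of real triples $X=(r,q,z)$, where $q_m\in\Ran\Pi_m^1$ for $m\in\Gamma_+$ and $z_m\in\R$ for $m\in\Gamma\setminus\{0\}$. Its norm is $\|X\|_{s,0}$, where
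\[
\|X\|_{s,t}=\|r\|_{s,t}+\sup_m\tau_m^{d/4}\|\hat\tau^{s+3/8-t}\theta_mq_m\|_2+\sup_m\tau(m)^{1-t}|z_m| .
\]
Since $\omega\le\tau$ and $\tau\ge\lambda$, we have
\begin{equation}\label{E:gain}
\|X\|_{s+t,0}+\lambda^t\|X\|_{s,0}\lesssim\|X\|_{s,-t},\qquad t\ge0.
\end{equation}

\begin{Prop}\label{P:linear}
There is a linear map $X\mapsto(v,W,\mu,f_0)$, independent of $s$, with the following properties. All its components are real, $W$ is $\Gamma$-periodic, $\mu_m\in\Ran\Pi_m^0$ and $\supp f_0\subset B_{R+1}$. Moreover,
\begin{multline*}
\|v\|_{s,-1}+\|\nabla v\|_{s,0}+|W|_{s,1/4}+\|W\|_{C^{\lfloor s\rfloor-2}}\\
+\|f_0\|_{s,1/4}+\sum_m\|\mu_m\|_2\lesssim\|X\|_{s,0},
\end{multline*}
and the triple
\[
LX=\Bigl(Pv+Wa_0+M\mu+f_0,\ \ \Pi_m^1\bigl(J_m(v,a_0)+J_m(a_0,v)\bigr),\ \ \Lambda_m(v)\Bigr)
\]
satisfies $\|LX-X\|_{s,-\delta/2}\lesssim\|X\|_{s,0}$.
\end{Prop}
\begin{proof}
All the operators involved are real, so we may construct complex solutions and take real parts at the end. We treat $r$, $q$ and $z$ separately, and assume $\|X\|_{s,0}=1$.

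\emph{Step 1: An identity in $Z_m$.} Let $f$ be a packet at $(y,\eta_k+\xi')$ supported in $Z_m$, where $k$ is a neighbor of $y$ in the cell $m$ and $|\xi'|\le\tau^{1/2+C\delta}$. Put
\[
\varphi=f\,b_{\bar k}^m,\qquad w_1=\frac{fa_0}{N},\qquad w_2=-\frac{\varphi\,a_0a_0^m}{NN^m}.
\]
Each $w_i$ is a sum of packets at $y$, with coefficients of bounded $\ell^1$ norm. Their frequencies are $\eta_j+\eta_{k'}+\xi'$, with $j$ in the cell $0$ and $k'$ in the cell $m$; for $w_1$ we have $k'=k$. Multiply a translate of such a packet by $b_l$. By Lemmas \ref{L:caps}(ii), \ref{L:random}(iii) and \ref{L:harmless}, the result is harmless of order $7/4$ unless $l=\bar\jmath$ or $l=\bar k'$. These exceptional terms are summed using $N=\sum b_jb_{\bar\jmath}$. Modulo harmless terms of order $7/4$, we obtain
\begin{equation}\label{E:exchange}
\begin{aligned}
(\Per w_1)\,a_0&\equiv f+(\varphi a_0/N)^{-m},\\
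\Per(w_1+w_2)\,a_0&\equiv f-\varphi a_0^m/N^m .
\end{aligned}
\end{equation}

\emph{Step 2: The case $X=(r,0,0)$.} Let $(y,\xi)$ be resonant. Then $|\xi|\le3\tau$, so Lemma \ref{L:random}(ii) applies. In case (a) we divide by the beam and set $w=e_{y\xi}/b_j$. Since the index is not favorable, $|\xi-\eta_j|\ge c_1\tau$. Hence $(\Per w)a_0-e_{y\xi}$ is harmless of order $3/2+2\delta$.

In case (b), let $m$ be the cell of $k$. If $\ell(y_k)-\ell(y)$ were the small combination, Lemma \ref{L:zones}(i) would give $m=0$, and the index would be favorable. Therefore $m\ne0$ and $|\sigma_m(y)|\lesssim\tau^{1/2+\delta_1}$. Apply Step 1 to $f=e_{y\xi}$. If $m\in\Gamma_+$, the second line of \eqref{E:exchange} gives $e_{y\xi}\equiv(\Per w)a_0+M_m\varphi$ with $w=w_1+w_2$. If $-m\in\Gamma_+$, the first gives $e_{y\xi}\equiv(\Per w)a_0-M_{-m}\varphi^{-m}$ with $w=w_1$.

The frequency of $\varphi$, and $|\sigma_m|$ on its support, are $\lesssim h_m\tau_m^{-\delta}$. So $\|(H_m^0)^n\varphi\|_2\lesssim(h_m\tau_m^{-\delta})^{2n}$ for every $n$. Thus $(1-\Pi_m^0)\varphi$ is negligible in $L^2$, and by interpolation so are its derivatives. We may therefore replace $\varphi$ by $\Pi_m^0\varphi$ in the multiplier.

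Now sum over the resonant indices, using that their coefficients at each site have sum $\lesssim\tau^{-s}$. By Lemma \ref{L:norms} we obtain
\[
r^{\rm res}=Wa_0+M\mu+r_1,\qquad |W|_{s,\delta/4}+\|r_1\|_{s,\delta/4}\lesssim1,
\]
where $r_1^{\rm res}$ is negligible. Put $v=\mathsf E(r+r_1)$ and $f_0=(r+r_1)^{\rm in}$. By \eqref{E:E}, the first component of $LX-X$ is bounded in $\|\cdot\|_{s,-3\delta/4}$. Also $\|v\|_{s,-3/2+\delta}+\|\nabla v\|_{s,-1/2+\delta}\lesssim1$. By Lemma \ref{L:norms}(iv), the second component satisfies the required bound with $t=-1/8+C\delta$. The third is $O(\tau(m)^{-5/4})$.

\emph{Step 3: The case $X=(0,q,0)$.} By Lemma \ref{L:Witten}(ii) and (iii),
\[
|\partial^\alpha q_m|\lesssim\tau^{-s-3/8+C\delta}h_m^{|\alpha|}\quad\text{on }Z_m.
\]
In the expansion of $q_m$ keep the indices with $|\sigma_m(y)|\le\frac72h_m$ and $|\xi|\le h_m\tau^\delta$, and call the sum $\tilde q$. Then $q_m-\tilde q$ is negligible with its derivatives, and $\theta_m=1$ on $\supp\tilde q$. Summing over the beams for which $b_k^m$ meets $Z_m$, put
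\[
\zeta_k=2A(\ell+i\eta_k),\qquad G=\sum_k|b_k^m|^2\zeta_k\bar\zeta_k^{\,T},\qquad v_k=(\bar\zeta_k\cdot G^{-1}\tilde q)\,b_k^m .
\]
Since $\ell=-\ell^m+O(h_m)$ on $Z_m$, Lemma \ref{L:random}(i) gives $G\gtrsim\tau^2$ there. The leading term of $J_m(v_k,b_{\bar k})$ is $|b_k^m|^2\zeta_k(\bar\zeta_k\cdot G^{-1}\tilde q)$. Hence
\begin{equation}\label{E:current}
\sum_kJ_m(v_k,b_{\bar k})=\tilde q+q'.
\end{equation}
Here $q'$ is a sum of packets of frequency at most $\tau^{1/2+C\delta}$, whose coefficients at each site have sum $\lesssim\tau^{-s-7/8+C\delta}$. The terms $J_m(v_k,b_l)$ with $l\ne\bar k$ oscillate with frequency $\gtrsim\tau^{3/4}$, so their projections are negligible.

Since $|p(y,\eta_k)|\lesssim\tau h_m$, the function $Pv_k$ is a sum of packets as in Step 1. Its coefficients at each site have sum $\lesssim\tau^{-s+1/8+C\delta}$. Apply the second line of \eqref{E:exchange}. By \eqref{E:Green} and \eqref{E:current}, the sum of the resulting functions $\varphi$ is
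\[
\sum_kb_{\bar k}^mPv_k=-D_m^*(\tilde q+q')+\sum_kv_k(Pb_{\bar k})^m.
\]
Set $\mu_m=D_m^*q_m\in\Ran\Pi_m^0$, and let $v_*$ be the sum of the $v_k$ over all $k$ and all $m\in\Gamma_+$. We have found $W$ with
\begin{gather*}
Pv_*+Wa_0+M\mu=r_1+r_2,\\
|W|_{s,1/8+C\delta}+\|r_1\|_{s,1/8+C\delta}+\|r_2\|_{s,-3/8+C\delta}\lesssim1,
\end{gather*}
where $r_1$ is harmless of order $7/4$.

Put $v=v_*-\mathsf Er_1$ and $f_0=-r_1^{\rm in}$. For $r_1$, Lemma \ref{L:packets} gains $\tau^{-1/4}$ in the remainder of \eqref{E:E}. So the first component of $LX$ is bounded in $\|\cdot\|_{s,-1/8+C\delta}$. We have $\|v\|_{s,-5/4}+\|\nabla v\|_{s,-1/4}\lesssim1$, which takes care of the third component.

It remains to estimate the second component. The elliptic part of $\mathsf Er_1$ is bounded in $\|\cdot\|_{s,-13/8+C\delta}$, and its gradient in $\|\cdot\|_{s,-5/8+C\delta}$. By Lemma \ref{L:norms}(iv) it contributes an error with $t=-1/4+C\delta$, and the favorable part contributes negligibly. The sets $Z_{m'}$ are disjoint and $Z_m+m=Z_{-m}$. Hence $v_*^m=0$ on $Z_m$, and only the terms of $v_*$ belonging to $m$ meet $Z_m$. By \eqref{E:current} and Lemma \ref{L:Witten}, $v_*$ contributes $q_m$ plus an error with $t=-1/2+C\delta$.

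In Steps 2 and 3, the bound on the derivatives of $W$ comes from Lemma \ref{L:norms}(ii). In both steps $\|\mu_m\|_2\lesssim\tau_m^{1-s}$, which is summable.

\emph{Step 4: The case $X=(0,0,z)$.} Take $W=\mu=f_0=0$ and
\[
v=\sum_mz_m\,b_{j(m)}/\Lambda_m(b_{j(m)}).
\]
Then $\Lambda_m(v)=z_m$ and $\|v\|_{s,-1}+\|\nabla v\|_{s,0}+\|Pv\|_{s,-K}\lesssim1$. The second component of $LX$ is negligible by Lemma \ref{L:norms}(iv).
\end{proof}

\section{Construction of the embedded eigenvalue}\label{S:proof}\noindent
We need one more operator, which accounts for the source inside the defect. Let $m\in\Gamma_+$. Set $x_*=30Rn_m$ for $x\in B_{11R}$, and $x_*=-30Rn_m-m$ for $x\in B_{11R}-m$. For a bounded function $\varrho$ supported in these two balls, define $T_m\varrho\in\Ran\Pi_m^1$ by
\[
\langle T_m\varrho,q\rangle=\int\varrho(x)\Bigl(\int_{[x_*,x]}e^{S_m(x)-S_m(x')}q(x')\cdot dx'\Bigr)dx,\qquad q\in\Ran\Pi_m^1.
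\]
By Lemma \ref{L:source}(i), applied to $m$ and $-m$, the exponential is at most $1$. The segments do not meet $Z_m$, so $T_m$ has negligible norm from $L^\infty$ to $L^2$. Suppose that $e^{S_m}\varrho$ has integral zero over each of the two balls. Since $D_m=e^{S_m}\nabla e^{-S_m}$, we then have
\begin{equation}\label{E:T}
\langle T_m\varrho,D_m\varphi\rangle=\langle\varrho,\varphi\rangle,\qquad\varphi\in\Ran\Pi_m^0 .
\end{equation}

\begin{Prop}\label{P:exterior}
For large $\lambda$ there are a real smooth $\Gamma$-periodic $W$ and a real $a\in C^1(\R^d)$ such that $(P+W)a=0$ outside $B_{11R}$ and
\[
\|W\|_{C^{k_0+2}}+\|a-a_0\|_{C^1}\lesssim\lambda^{-K}.
\]
\end{Prop}
\begin{proof}
Given $X$, take $(v,W,\mu,f_0)$ from Proposition \ref{P:linear}. Put $a=a_0+v$ and $f=\lambda^{-2K}\Theta-f_0$. Let $\mathcal F(X)$ be the triple formed by the left sides of
\begin{align}
(P+W)a+M\mu-f&=0,\label{E:1}\\
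\Pi_m^1J_m(a,a)+T_m(a^mf-af^m)&=0,\qquad m\in\Gamma_+,\label{E:2}\\
\lambda^{2K}\int e^{S_m}fa^m\Big/\int e^{S_m}\Theta&=0,\qquad m\in\Gamma\setminus\{0\}.\label{E:3}
\end{align}
The second component of $\mathcal F(0)$ is negligible by Lemma \ref{L:norms}(iv), and the third is zero. Since $\|\Theta\|_{s,0}\lesssim\lambda^s$, we have $\mathcal F(0)\in\mathcal X_s$ for all $s$, and $\|\mathcal F(0)\|_{K,0}\lesssim\lambda^{-K}$.

Write $\mathcal F(X)=\mathcal F(0)+X+\mathcal KX+\mathcal Q(X,X)$, with $\mathcal K$ linear and $\mathcal Q$ bilinear. Then
\begin{equation}\label{E:KQ}
\|\mathcal KX\|_{s,-\delta/2}\lesssim\|X\|_{s,0},\qquad\|\mathcal Q(X,X')\|_{s,-\delta/2}\lesssim\|X\|_{s,0}\|X'\|_{s,0}.
\end{equation}
Indeed, the terms containing $T_m$ are negligible. So are the terms of \eqref{E:3} containing $f_0$, by Lemma \ref{L:source}(i). The remaining terms are $LX-X$, $Wv$ and $\Pi^1_mJ_m(v,v)$. They are covered by Proposition \ref{P:linear} and Lemma \ref{L:norms}(iii), (iv).

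By \eqref{E:gain} and \eqref{E:KQ}, the map $X\mapsto X-\mathcal F(X)$ is a contraction of the unit ball of $\mathcal X_K$ when $\lambda$ is large. Its fixed point solves \eqref{E:1}--\eqref{E:3} and has norm $\lesssim\lambda^{-K}$. The same inequalities show that if the fixed point lies in $\mathcal X_s$, then it lies in $\mathcal X_{s+\delta/2}$. Hence it lies in every $\mathcal X_s$, and $W$ is smooth.

We show that $\mu=0$. The function $a$ is bounded and $|\nabla a|\lesssim\tau$. By \eqref{E:1}, $a\in H^2_{\rm loc}$. With $\varrho=a^mf-af^m$, Green's identity gives
\[
-D_m^*J_m(a,a)=\varrho-a^mM\mu+a(M\mu)^m .
\]
Pair this with $\mu_m$. Integration by parts is justified by Lemma \ref{L:Witten}(ii). Equation \eqref{E:3} for $m$ and $-m$ allows us to use \eqref{E:T}. Since $D_m\mu_m\in\Ran\Pi_m^1$, equation \eqref{E:2} gives $-\langle J_m(a,a),D_m\mu_m\rangle=\langle\varrho,\mu_m\rangle$. Therefore
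\[
\langle a^mM\mu-a(M\mu)^m,\mu_m\rangle=0.
\]
The only term which meets $Z_m$ is $a^mM_m\mu_m$. Its contribution is
\[
\int\theta_m\mu_m^2\,\frac{a^ma_0^m}{N^m}\,dx=(1+o(1))\|\mu_m\|_2^2 .
\]
Here we used that $a-a_0$ is uniformly small, and that $a_0^2-N$ consists of terms of frequency $\gtrsim\tau^{3/4}$ on $Z_m+m$. Outside $Z_m$, Lemma \ref{L:Witten}(ii) applies to $\mu_m$. It follows that
\[
\|\mu_m\|_2\lesssim\tau_m^{-1}\sum_{m'}\|\mu_{m'}\|_2.
\]
The sum is finite and $\sum_m\tau_m^{-1}\lesssim1/\lambda$. Hence $\mu=0$. Since $\supp f\subset B_{11R}$, the proposition follows from \eqref{E:1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
We may assume $\epsilon_0<1$. Having no eigenvalue in $(-\infty,E_*+1]$ is stable under uniformly small changes of the coefficients which keep the period lattice. Indeed, each number in this interval is missed by the spectrum of some fibre. By compactness finitely many fibres suffice, and their eigenvalues depend continuously on the coefficients by the min-max principle. Being an interior point of a band is stable for the same reason.

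Choose $\epsilon$ so small that $\|A-I\|_{C^{k_0}}<\epsilon_0/3$ and that $H_1=-\Div A\nabla+V_0$ has no eigenvalue in $(-\infty,E_*+1]$. We also require that its spectrum comes within $\epsilon_0/4$ of $E$. Then fix $\kappa,R,\rho$, and regard $H_1$ as $\Gamma$-periodic. Its bands near $E$ are nondegenerate intervals, so one of them has an interior point $E'$ with $|E'-E|<\epsilon_0/3$.

Apply Proposition \ref{P:exterior} with $V_0$ replaced by $V_0+E-E'$, and put $V=V_0+E-E'-W$. Then (i) and (ii) hold for large $\lambda$.

The function $u_0=e^Fa$ is smooth and solves $Hu_0=Eu_0$ outside $B_{11R}$. It satisfies $|u_0|\lesssim e^{-\tau}$. By Lemma \ref{L:source}(iii) and the inequality $K>d$, $u_0$ and $\nabla u_0$ have no common zero on $|x|=20R$. In particular, $u_0$ does not vanish identically near this sphere.

There is a real smooth function $u_1$ on $\R^d$ which equals $u_0$ near $\{|x|\ge20R\}$ and has $0$ as a regular value on $B_{20R}$. To obtain it, extend $u_0$ smoothly inward and add $t\chi$. Here $\chi$ is supported in the open ball and equals $1$ except in a thin shell where the zeros are already regular. The small number $t$ is chosen by Sard's theorem.

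The function $f_1=(H-E)u_1$ has compact support in the open ball. Put
\[
\phi=\frac{f_1}{2(A\nabla u_1\cdot\nabla u_1+u_1^2)},\qquad u=u_1e^{\phi u_1},
\]
with $\phi=0$ outside the ball. Then $u$ has the same zeros as $u_1$, and they are regular in $B_{20R}$. At these zeros
\[
(H-E)u=f_1-2\phi\,A\nabla u_1\cdot\nabla u_1=0.
\]
Hence $(H-E)u=-Qu$ for a real $Q\in C_0^\infty(\R^d)$. Since $u\in L^2$ and $H+Q$ is essentially self-adjoint on $C_0^\infty$, this proves (iii).
\end{proof}

\section{An application to operators in divergence form}\label{S:div}\noindent
The potentials can be removed, so that the defect is a local change of an acoustic medium.

\begin{Thm}
Let $d\ge3$ and $0<E<E_*$. There are real, smooth, positive definite matrix functions $A_0$ and $A_1$ on $\R^d$, equal outside a ball, with the following properties. The matrix $A_0$ is periodic and can be taken arbitrarily close to $I$ in any $C^{k_0}$ norm. The operator $-\Div A_0\nabla$ satisfies (ii) of Theorem \ref{T:main}, and $E$ is an eigenvalue of $-\Div A_1\nabla$.
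\end{Thm}
\begin{proof}
Use the preceding construction with $V_0=0$ and small $\epsilon_0$, and put $\varrho_0=1-V/E$. For $\psi\in C_0^\infty$, the function $w=e^{-\psi}u$ satisfies
\begin{gather*}
-\Div(e^{2\psi}A\nabla w)=E\varrho_1w,\\
E\varrho_1=e^{2\psi}\bigl(\Div A\nabla\psi+A\nabla\psi\cdot\nabla\psi+E\varrho_0-Q\bigr).
\end{gather*}
Take $\psi$ radial, with $\psi'(r)=C_1r$ on a ball containing $\supp Q$. Outside this ball, let $\psi'\ge0$ return to zero with $\psi''\ge-E/10$. Since $A$ is $C^1$-close to $I$, we get $\varrho_1>0$ when $C_1$ is large.

Add to $\psi$ a function $t\chi((x-x_1)/R_1)$ with disjoint support, where $0\le\chi\in C_0^\infty$ is nonzero and $|t|\le1$. For large $R_1$, $\varrho_1$ remains positive, and $\int(\varrho_1-\varrho_0)$ has the sign of $t$ at $t=\pm1$. Choose $t$ so that this integral vanishes.

Let $\bar\varrho$ be the mean of $\varrho_0$. Apply Moser's theorem \cite{Mo}, first on the torus and then with compact support. It gives diffeomorphisms $\Psi_0,\Psi_1$ of $\R^d$, equal outside a ball, such that $\det\nabla\Psi_i=\varrho_i/\bar\varrho$ and $\Psi_0$ commutes with $\Gamma$. Put
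\[
A_0=\Bigl(\frac{\nabla\Psi_0\,A\,\nabla\Psi_0^T}{\varrho_0}\Bigr)\circ\Psi_0^{-1},\qquad
A_1=\Bigl(\frac{e^{2\psi}\nabla\Psi_1\,A\,\nabla\Psi_1^T}{\varrho_1}\Bigr)\circ\Psi_1^{-1}.
\]
Then $w\circ\Psi_1^{-1}$ is an eigenfunction of $-\Div A_1\nabla$ with eigenvalue $E$. As $\lambda\to\infty$, $\varrho_0$ tends to $E'/E$ in $C^{k_0+2}$. So Moser's map $\Psi_0$ tends to the identity in $C^{k_0+1}$, and $A_0\to(E/E')A$ in $C^{k_0}$. The spectral assertions now follow from the stability argument in the proof of Theorem \ref{T:main}.
\end{proof}

\end{document}
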